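\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathscr{E}}
\def\p{\mathfrak{p}}
\def\Av{\mathbf{E}}

\title{Density of rational points on random\\ del Pezzo surfaces of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Keywords:} del Pezzo surfaces of degree 1, Zariski density, elliptic surface,\\ root number, rank jump\end{center}

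\begin{abstract}
The rational points on a del Pezzo surface of degree 1 over a number field are expected to be Zariski dense. This is known only for special surfaces, even if Tate--Shafarevich groups are assumed to be finite. We prove that, over every number field, the parity conjecture implies density for 100\% of the surfaces $ay^2=x^3+f(z,w)x+g(z,w)$, and for 100\% of the quadratic twists of each non-isotrivial elliptic surface over $\P^1$. The underlying theorem on root numbers is unconditional: it needs neither Chowla's conjecture nor the squarefree conjecture. Over $\Q$ we also prove two unconditional results on rational points. A positive proportion of del Pezzo surfaces of degree 1 with a marked point have dense rational points, and 100\% of the surfaces $y^2=x^3+fx+g$ of height at most $H$ have at least $H^2/(\log H)^3$ fibers of positive rank.
\end{abstract}

\section{Introduction}

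Let $k$ be a number field. By an elliptic surface $\E$ over $k$ we mean an elliptic fibration over $\P^1$ with a section, so that $\E$ has an equation
\begin{equation}\label{eq:E}
y^2=x^3+f(t)x+g(t),\qquad f,g\in k[t],\qquad \Delta=4f^3+27g^2\neq0 .
\end{equation}
We write $\E_t$ for the fiber over $t$. For $a\in k^*$ we write $\E^a$ for the quadratic twist, in which $y^2$ is replaced by $ay^2$. The surface is \textit{non-isotrivial} if $j(\E_t)$ is not constant. When $\E$ has no section of infinite order, the problem of rank jumps takes the following form.

\begin{question}\label{q:jump}
Do infinitely many fibers of $\E$ have positive rank over $k$?
\end{question}

Our main interest is in the elliptic surfaces that come from del Pezzo surfaces of degree~1. Each such del Pezzo surface can be written in $\P(2,3,1,1)$ as
\begin{equation}\label{eq:S}
S_{a,f,g}\colon\quad ay^2=x^3+f(z,w)x+g(z,w),
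\end{equation}
where $a\in k^*$ and $f,g$ are forms of degrees 4 and 6. The base point of the anticanonical pencil is rational, and blowing it up gives an elliptic surface. A positive answer to Question~\ref{q:jump} for that surface gives a positive answer to the next question, which motivated the study of torsion points and concurrent lines by Desjardins and Winter \cite{DWtors}.

\begin{question}\label{q:dense}
If $S$ is a del Pezzo surface of degree 1 over $k$, is $S(k)$ Zariski dense?
\end{question}

Recall that the \textit{parity conjecture} over $k$ states that $(-1)^{\operatorname{rk}E(k)}$ equals the root number $W(E)$ for every elliptic curve $E$ over $k$. It follows from the finiteness of Tate--Shafarevich groups of elliptic curves over number fields \cite{DDparity}. For $a$ in the ring of integers $O_k$, let $\|a\|$ be the largest absolute value of a conjugate of $a$. For a polynomial, $\|\cdot\|$ denotes the maximum over its coefficients.

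\begin{theorem}\label{thm:main}
Assume the parity conjecture over $k$. Among the triples $(a,f,g)$ with coefficients in $O_k$ and $\|a\|,\|f\|,\|g\|\leq H$, the proportion for which $S_{a,f,g}$ is a del Pezzo surface of degree 1 with a Zariski dense set of $k$-points tends to $1$ as $H\to\infty$.
\end{theorem}

We deduce this from an unconditional result. Say that \textit{the root number varies} on $\E$ if, for each $\epsilon=\pm1$, the set of $t\in k$ with $\E_t$ smooth and $W(\E_t)=\epsilon$ has positive upper density when $k$ is ordered by Weil height. In particular, both sets are then infinite.

\begin{theorem}\label{thm:root}
Let $k$ be a number field.
\begin{enumerate}
\item[(i)] Let $\E$ be any non-isotrivial elliptic surface over $k$. The root number varies on $\E^a$ for 100\% of the non-zero $a\in O_k$, ordered by $\|a\|$.
\item[(ii)] Fix $d_1,d_2\geq1$, and order the triples $(a,f,g)$ with $a\in O_k$, $f,g\in O_k[t]$, $\deg f\leq d_1$ and $\deg g\leq d_2$ by $\max(\|a\|,\|f\|,\|g\|)$. For 100\% of them, $ay^2=x^3+f(t)x+g(t)$ is an elliptic surface on which the root number varies.
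\end{enumerate}
\end{theorem}

There is no restriction on the degrees here, so the theorem also covers elliptic K3 surfaces and surfaces of Kodaira dimension 1.

\begin{corollary}\label{cor:twists}
Assume the parity conjecture over $k$, and let $\E$ be a non-isotrivial elliptic surface over $k$. Then $\E^a(k)$ is Zariski dense for 100\% of $a\in O_k$. In particular, $\E$ has dense rational points over a quadratic extension of $k$.
\end{corollary}

Over $\Q$ we can also prove density without any conjecture, for surfaces with one more point. Let $P\in S(\Q)$ be a point of infinite order on a smooth fiber. By Lemma \ref{lem:normal}, there is an affine equation for $S$ in which $P$ is the origin and which has the form
\begin{equation}\label{eq:pointed}
y=x^2+R_3+R_4+R_5+R_6,
\end{equation}
where the following polynomials have integer coefficients:
\begin{align*}
R_3&=a_0x^3+a_1x^2t+a_2xt^2+a_3t^3+(a_4x+a_5t)y, & R_5&=c_0t^3y+c_1xt^4+c_2t^5,\\
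R_4&=b_0y^2+b_1xty+b_2x^2t^2+b_3xt^3+b_4t^4+b_5t^2y, & R_6&=dt^6.
\end{align*}
This is an analogue of the Tate normal form of an elliptic curve with a point. Replacing $(x,y,t)$ by $(\lambda x,\lambda^2y,\lambda t)$ multiplies $R_n$ by $\lambda^{n-2}$ in (\ref{eq:pointed}). We therefore define the \textit{height} of the equation as $\max(|a_i|,|b_i|^{1/2},|c_i|^{1/3},|d|^{1/4})$.

\begin{theorem}\label{thm:pointed}
When the equations (\ref{eq:pointed}) are ordered by height, those that define a del Pezzo surface of degree 1 with a Zariski dense set of $\Q$-points have positive lower density.
\end{theorem}

Our last theorem, also unconditional, shows that points of infinite order almost always exist, and lie on many fibers. It includes the isotrivial case $f=0$.

\begin{theorem}\label{thm:many}
Let $f$ be an integral binary quartic form with $\|f\|\leq H^4$. Among the integral binary sextic forms $g$ with $\|g\|\leq H^6$, the proportion for which $y^2=x^3+fx+g$ has at least $H^2/(\log H)^3$ smooth fibers of positive rank over $\Q$ tends to $1$ as $H\to\infty$, uniformly in $f$.
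\end{theorem}

\begin{remark}
We do not answer Question \ref{q:dense} for every surface. Moreover, a proportion depends on the normal form used to count. Theorems \ref{thm:main}, \ref{thm:pointed} and \ref{thm:many} use three different ones, so their conclusions cannot be combined. The proof of Theorem \ref{thm:main} needs $a$ to vary. For $a=1$ it gives only a positive proportion (Example \ref{ex:seven}).
\end{remark}

\begin{remark}
Unconditional answers to Question \ref{q:dense} have come from geometry. Koll\'ar and Mella \cite{KM} prove unirationality when $S$ has a conic bundle. Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP} give unirational examples of Picard rank 1, in which Galois acts on the lines through a proper subgroup of $W(E_8)$. Further special families are treated in \cite{Ulas,DWdens,DJ}. The work closest to Theorem \ref{thm:pointed} is that of Salgado and van Luijk \cite{SvL}. They attach a curve of genus at most one to a point of $S$. They prove density when this curve has infinitely many rational points and some non-degeneracy conditions hold. We use their curve. What is new is that in the normal form (\ref{eq:pointed}) it runs evenly through all binary quartics, so that results of Bhargava, Shankar and Skinner \cite{Bh,BSh,BSk} apply. We also note that the question on eight concurrent lines left open in \cite{DWtors} has been settled by van Luijk and de Vries \cite{vLdV}.
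\end{remark}

\begin{remark}
Root numbers were used by V\'arilly-Alvarado \cite{VA}, and recently by Diao \cite{Diao}, to prove conditional density for most isotrivial del Pezzo surfaces of degree 1. For non-isotrivial surfaces over $\Q$, the results closest to Theorem \ref{thm:root} are those of Helfgott \cite{Hel} and Desjardins \cite{Des}. They obtain variation of the root number from Chowla's conjecture and the squarefree conjecture for the factors of $\Delta$. Both conjectures are open for irreducible binary forms of degree 12, which is the case of a general del Pezzo surface of degree 1. Averaged versions of Chowla's conjecture, as in \cite{Ter}, concern values of $t$ that are bounded in terms of the coefficients, so they do not give infinitely many fibers. We avoid both conjectures by never computing an individual root number. We use only products of four root numbers, in which all large primes cancel.
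\end{remark}

Section \ref{sec:back} collects the facts that we need. In Section \ref{sec:twists} we prove Theorems \ref{thm:main} and \ref{thm:root} and Corollary \ref{cor:twists}. Theorem \ref{thm:pointed} is proved in Section \ref{sec:pointed}, and Theorem \ref{thm:many} in Section \ref{sec:many}. These three sections are independent of each other.

\section{Background}\label{sec:back}

\subsection{The elliptic surface}

The del Pezzo surfaces of degree 1 are the smooth sextics in $\P(2,3,1,1)$ that avoid the two singular points of this space. The surface (\ref{eq:S}) is of this kind whenever $a\neq0$ and $4f^3+27g^2$ has 12 distinct roots. The anticanonical pencil is given by $(z:w)$. We call its members the \textit{fibers} of $S$, and take the base point as the origin of each smooth fiber. A fiber of positive rank lies in the Zariski closure of $S(k)$. Hence $S(k)$ is dense as soon as infinitely many fibers have positive rank, and the same holds for any elliptic surface.

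We use two facts on a torsion point of an elliptic curve over $\Q$. Its order is at most 12 \cite{Maz}. If it is non-zero, then its coordinates on any model $y^2=x^3+Ax+B$ with $A,B\in\Z$ are integers (Nagell--Lutz).

\subsection{Root numbers}

For an elliptic curve $E$ over $k$ we have $W(E)=\prod_v w_v(E)$, where $v$ runs over the places of $k$. The local root number $w_v(E)=\pm1$ depends only on the isomorphism class of $E$ over $k_v$. It has the following properties.
\begin{enumerate}
\item[(R1)] It is a locally constant function of the coefficients of a smooth Weierstrass equation over $k_v$ \cite[Proposition 3.3]{DDparity}; see also \cite{Hel}.
\item[(R2)] Let $\p\nmid6$ be a prime. Then $w_\p(E)=1$ for good or non-split multiplicative reduction, and $w_\p(E)=-1$ for split multiplicative reduction. If $E$ is a ramified quadratic twist of a curve of one of these three types, then $w_\p(E)=(-1)^{(N\p-1)/2}$ \cite[Theorem 2]{Roh}.
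\end{enumerate}

\subsection{Counting}

Put $n=[k:\Q]$ and $O(A)=\{a\in O_k\setminus\{0\}:\|a\|\leq A\}$. As $A\to\infty$, the size of $O(A)$ is asymptotic to a positive constant times $A^n$, and $O(A)$ is equidistributed modulo every fixed non-zero ideal. A fixed non-zero polynomial vanishes on a proportion $o(1)$ of the integral points of a box whose sides all tend to infinity. Finally, let $\Sigma$ be a finite set of places and $U\subset\prod_{v\in\Sigma}k_v$ a non-empty open set. Then $k\cap U$ has positive density in $k$ with respect to the Weil height, by the equidistribution of rational points on $\P^1$ \cite{Pey}.

\section{The case of twists: proof of Theorems \ref{thm:main} and \ref{thm:root}}\label{sec:twists}

Let $\E$ be as in (\ref{eq:E}), and fix $\epsilon=\pm1$. Define the set of bad twists by
$$B(\E)=\big\{a\in k^*:\ \{t\in k:\Delta(t)\neq0,\ W(\E^a_t)=\epsilon\}\text{ has density zero}\big\}.$$
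We first show that $B(\E)$ cannot contain certain quadruples. We then show that a set without such quadruples is small.

\begin{definition}
A prime $\p\nmid6$ of $k$ is a \textit{switching prime} for $\E$ if there are $t_0,t_1\in k_\p$ with $\Delta(t_0)\Delta(t_1)\neq0$ such that $\E_{t_0}$ has good reduction and $j(\E_{t_1})$ is not integral. We put $s_\p(\E)=1$ if $\p$ is a switching prime, and $s_\p(\E)=0$ otherwise.
\end{definition}

The cancellation in the next proof is the one behind the Dokchitsers' examples of biquadratic fields over which all elliptic curves defined over $\Q$ have root number $+1$; see \cite{DDmod}.

\begin{proposition}\label{prop:four}
Let $a_1,a_2,a_3,a_4\in k^*$ be such that $a_1a_2a_3a_4$ is a square. Suppose that their classes in $k_\p^*/k_\p^{*2}$ are pairwise distinct for some switching prime $\p$. Then not all of them lie in $B(\E)$.
\end{proposition}

\begin{proof}
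For a place $v$ and $t\in k_v$ with $\Delta(t)\neq0$, put $\omega_v(t)=\prod_{i=1}^4w_v(\E_t^{a_i})$. Let $\Sigma$ be the set of places $v$ at which the classes of the $a_i$ in $k_v^*/k_v^{*2}$ are pairwise distinct. It contains $\p$. It is finite, because units have only two square classes at an odd prime. If $v\notin\Sigma$, then two of the four classes are equal. Since the product of all four is trivial, the other two are equal as well, so $\omega_v(t)=1$. For $t\in k$ with $\Delta(t)\neq0$ we therefore have
\begin{equation}\label{eq:four}
\prod_{i=1}^4W(\E_t^{a_i})=\prod_{v\in\Sigma}\omega_v(t).
\end{equation}

The group $k_\p^*/k_\p^{*2}$ has order 4, so $\omega_\p(t)$ is the product over all quadratic twists of $\E_t$ over $k_\p$. Two twists of $\E_{t_0}$ have good reduction. One twist of $\E_{t_1}$ has split multiplicative reduction, and one has non-split multiplicative reduction. In both cases the remaining two twists have equal root numbers, by (R2). Hence $\omega_\p(t_0)=1$ and $\omega_\p(t_1)=-1$.

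For each $v\in\Sigma\setminus\{\p\}$ choose $t_v\in k_v$ with $\Delta(t_v)\neq0$. Then choose $t_\p\in\{t_0,t_1\}$ such that $\prod_{v\in\Sigma}\omega_v(t_v)=-1$. By (R1), the product (\ref{eq:four}) equals $-1$ for all $t\in k$ in a neighborhood of $(t_v)_{v\in\Sigma}$. For each such $t$, both signs occur among the four numbers $W(\E^{a_i}_t)$. These $t$ have positive density, so they cannot be covered by four sets of density zero.
\end{proof}

The next argument is in the spirit of Daboussi and K\'atai \cite{Kat}. It is essential that its error term does not depend on $\E$.

\begin{proposition}\label{prop:sieve}
Let $\Lambda\geq1$. Let $\Pi\subset O_k$ be a finite set of generators of distinct prime ideals, all of whose conjugates have absolute value at least $\Lambda$. Let $V$ be a finite set of primes not dividing $6$. For distinct $\pi,\pi'\in\Pi$, let $V(\pi,\pi')$ be the set of $\p\in V$ modulo which $\pi\pi'$ is not a square. Then, as $A\to\infty$,
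\begin{equation}\label{eq:sieve}
\frac{\#(B(\E)\cap O(A))}{\#O(A)}\leq\prod_{\pi\in\Pi}\Big(1-\frac1{N(\pi)}\Big)+\Lambda^{-n}+\sum_{\{\pi,\pi'\}}\ \prod_{\p\in V(\pi,\pi')}\Big(1-\frac{s_\p(\E)}{2N\p}\Big)+o(1).
\end{equation}
Here $N(\pi)$ is the norm of the ideal $(\pi)$, the sum is over pairs of distinct elements of $\Pi$, and the term $o(1)$ depends only on $k,\Lambda,\Pi,V$ and $A$.
\end{proposition}

\begin{proof}
The first term accounts for the elements of $O(A)$ that are divisible by no $\pi\in\Pi$. Put
$$M_\pi=\{m\in O_k:\pi m\in B(\E)\cap O(A)\}\subset O(A/\Lambda).$$
By inclusion--exclusion, the number of remaining elements of $B(\E)\cap O(A)$ is at most
$$\sum_{\pi}\#M_\pi\leq\#\bigcup_\pi M_\pi+\sum_{\{\pi,\pi'\}}\#(M_\pi\cap M_{\pi'}).$$
The union lies in $O(A/\Lambda)$, which gives the second term of (\ref{eq:sieve}).

Let $\p\in V(\pi,\pi')$ be a switching prime of norm $q$, and let $m,m'\in M_\pi\cap M_{\pi'}$. The four elements $\pi m,\pi'm,\pi m',\pi'm'$ lie in $B(\E)$, and their product is a square. At $\p$, the elements $\pi$ and $\pi'$ are units in different square classes. If $v_\p(m)$ and $v_\p(m')$ had different parities, then the four elements would have distinct square classes at $\p$, contradicting Proposition \ref{prop:four}.

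So $v_\p$ has constant parity on $M_\pi\cap M_{\pi'}$. Hence either $v_\p\neq1$ on this whole set, or $v_\p\geq1$ on this whole set. These are conditions modulo $\p^2$ of densities $1-1/q+1/q^2$ and $1/q$, and both densities are at most $1-1/(2q)$. As $M_\pi\cap M_{\pi'}\subset O(A)$, the Chinese remainder theorem gives the third term. All the congruence conditions used have a modulus that depends only on $\Pi$ and $V$, so the error is uniform in $\E$.
\end{proof}

\begin{lemma}\label{lem:switch}
Let $d_1,d_2\geq1$, and let $\p\nmid6$ be a prime. Among the residue classes modulo $\p$ of pairs $f,g\in O_k[t]$ of degrees at most $d_1,d_2$, a proportion of at least $1/5$ consists only of pairs for which $\p$ is a switching prime.
\end{lemma}

\begin{proof}
Let $q=N\p\geq5$, and choose $f,g$ over $\mathbb{F}_q$ uniformly at random. The solutions of $4\alpha^3+27\beta^2=0$ in $\mathbb{F}_q^2$ are the $q$ pairs $(-3c^2,2c^3)$. Let $Z$ be the number of $t\in\mathbb{F}_q$ with $\Delta(t)=0$ and $f(t)\neq0$. The pairs $(f(t),g(t))$ for $t\in\mathbb{F}_q$ are uniformly distributed and pairwise independent. So $Z$ has mean $\mu=1-1/q$, and $Z^2$ has mean at most $\mu+\mu^2$. By Cauchy--Schwarz, $Z>0$ with probability at least $\mu/(1+\mu)\geq4/9$. Moreover, $\Delta(0)=0$ with probability $1/q\leq1/5$.

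Hence, with probability at least $4/9-1/5>1/5$, we have both $Z>0$ and $\Delta(0)\neq0$. For any pair in such a class, take $t_0=0$. For $t_1$ take a lift, with $\Delta(t_1)\neq0$, of an element counted by $Z$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:root}}]
It suffices to treat each sign $\epsilon$ separately. Let $\eta>0$, and choose $\Lambda\geq1$ with $\Lambda^{-n}<\eta$. By Dirichlet's unit theorem, every principal ideal of large enough norm has a generator all of whose conjugates have absolute value at least $\Lambda$. The sum of $1/N\p$ over the principal primes diverges. So we can choose $\Pi$ such that the first term of (\ref{eq:sieve}) is less than $\eta$, and we can do so while avoiding any given finite set of primes.

(i) The non-constant function $j(\E_t)$ has a pole in $\P^1(L)$ for some finite Galois extension $L/k$. If $\p$ splits completely in $L$, then this gives a pole in $\P^1(k_\p)$, near which $j$ is not integral. A fixed smooth fiber over $k$ has good reduction at all but finitely many primes. Hence all but finitely many primes that split completely in $L$ are switching primes.

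Choose $\Pi$ so as to avoid the primes that ramify in $L$. For distinct $\pi,\pi'\in\Pi$, the field $k(\sqrt{\pi\pi'})$ is ramified at $(\pi)$, so it is not contained in $L$. By Chebotarev's theorem, a positive density of primes split completely in $L$ and are inert in $k(\sqrt{\pi\pi'})$. We can therefore choose $V$ such that the third term of (\ref{eq:sieve}) is less than $\eta$. Thus $B(\E)\cap O_k$ has upper density at most $3\eta$, and $\eta$ was arbitrary.

(ii) We may discard the triples with $a=0$ or $\Delta=0$. Take $A=H$ in (\ref{eq:sieve}), and average over the pairs $(f,g)$ with $\|f\|,\|g\|\leq H$. These pairs are equidistributed modulo the product of the primes in $V$. By Lemma \ref{lem:switch}, the average of the third term is at most
$$\sum_{\{\pi,\pi'\}}\ \prod_{\p\in V(\pi,\pi')}\Big(1-\frac1{10N\p}\Big)+o(1).$$
Since $\pi\pi'$ is not a square in $k$, it is a non-square modulo a set of primes of density $1/2$. So the sum is less than $\eta$ for a suitable $V$. The triples with $a\in B(\E)$ thus have upper density at most $3\eta$, for every $\eta>0$.
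\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:twists}}]
Under the parity conjecture, a fiber with root number $-1$ has positive rank. So an elliptic surface on which the root number varies has dense rational points. For 100\% of the triples in Theorem \ref{thm:main}, we have $a\neq0$ and $4f^3+27g^2$ has 12 distinct roots. The theorem now follows from Theorem \ref{thm:root}(ii) with $(d_1,d_2)=(4,6)$, applied to $f(t,1)$ and $g(t,1)$. The corollary follows from Theorem \ref{thm:root}(i), since $\E$ and $\E^a$ are isomorphic over $k(\sqrt a)$.
\end{proof}

\begin{example}\label{ex:seven}
Take $k=\Q$, and assume the parity conjecture. The numbers $1,-1,7,-7$ represent the four square classes of $\Q_7^*$, and their product is a square. So if 7 is a switching prime for $\E$, then one of these four twists has dense rational points. Now order the surfaces $S_{1,f,g}$ by $\max(\|f\|^{1/4},\|g\|^{1/6})$. Twisting by $a$ replaces $(f,g)$ by $(a^2f,a^3g)$, which multiplies this height by $|a|^{1/2}$. By Lemma \ref{lem:switch}, a positive proportion of the surfaces $S_{1,f,g}$ have dense rational points.
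\end{example}

\section{The case of a marked point: proof of Theorem \ref{thm:pointed}}\label{sec:pointed}

For an equation (\ref{eq:pointed}), let $S\subset\P(2,3,1,1)$ be the sextic that it defines, with $t=z$ on the chart $w=1$. Let $P$ be the origin of this chart. We call the equation \textit{general} if $S$ is a del Pezzo surface of degree 1, the fiber of $P$ is smooth, and $mP\neq0$ on this fiber for $1\leq m\leq12$.

\begin{lemma}\label{lem:normal}
Let $S$ be a del Pezzo surface of degree 1 over a field of characteristic $0$. Let $P$ be a rational point on a smooth fiber, with $2P\neq0$ and $3P\neq0$. Then $(S,P)$ has an equation (\ref{eq:pointed}), and over $\Q$ its coefficients can be taken in $\Z$. Moreover, 100\% of the integral equations (\ref{eq:pointed}) are general.
\end{lemma}

\begin{proof}
Choose coordinates in which $P$ is the origin of the chart $w=1$. The affine equation of $S$ is a combination of the 23 monomials $x^iy^jt^l$ with $2i+3j+l\leq6$. These are $1,x,t,x^2,xt,t^2,y$ and the 16 monomials in $R_3,\ldots,R_6$. The constant term is zero, and the coefficient of $y$ is non-zero because $2P\neq0$.

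A substitution $y\mapsto y+\alpha x+\beta t$ removes the terms $x$ and $t$. A further substitution $y\mapsto y+\gamma xt+\delta t^2$ removes the terms $xt$ and $t^2$. The tangent line to the fiber at $P$ is now $y=0$. As $3P\neq0$, the point $P$ is not a flex, so the coefficient of $x^2$ is non-zero. Rescaling $y$ and the equation gives (\ref{eq:pointed}), and the substitution $(x,y,t)\mapsto(\lambda x,\lambda^2y,\lambda t)$ clears denominators.

Being general is a Zariski open condition on the 16 coefficients. It is non-empty by the first statement over $\mathbb{C}$, which proves the last statement.
\end{proof}

We now write down the curve of Salgado and van Luijk \cite{SvL}. It parametrizes the curves $x=x(t)$, $y=y(t)$, with $\deg x\leq2$ and $\deg y\leq3$, that meet $S$ at $P$ with multiplicity at least~5. Regard the $R_i$ as functions of $(x,y,t)$, and put $K(p)=R_3(p,p^2,1)$. Substitute
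\begin{equation}\label{eq:section}
x=pt+qt^2,\qquad y=p^2t^2+(2pq+K(p))t^3
\end{equation}
in $x^2-y+R_3+\cdots+R_6$. The result has degree at most 6 in $t$, and its terms of degree at most 3 cancel. So it equals $t^4(F_4+F_5t+F_6t^2)$ for polynomials $F_i(p,q)$.

At $(p,p^2,1)$ we have $\partial_yR_3=a_4p+a_5$ and $\partial_xR_3+2p\,\partial_yR_3=K'(p)$. It follows that
$$F_4=q^2+K'(p)q+(a_4p+a_5)K(p)+R_4(p,p^2,1).$$
With $v=q+K'(p)/2$, the affine curve $C\colon F_4=0$ thus has the equation $v^2=G(p)$, where
\begin{equation}\label{eq:G}
G(p)=\Big(\tfrac14K'(p)^2-(a_4p+a_5)K(p)-b_5p^2\Big)-\big(b_0p^4+b_1p^3+b_2p^2+b_3p+b_4\big).
\end{equation}
Note that $\deg G\leq4$. For the other two coefficients we need only that
\begin{equation}\label{eq:F56}
F_5=c_0p^2+c_1p+c_2+U_5,\qquad F_6=d+U_6,
\end{equation}
where $U_5$ does not involve $c_0,c_1,c_2,d$, and $U_6$ does not involve $d$. The next lemma is a form of the criterion in \cite{SvL}.

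\begin{lemma}\label{lem:criterion}
Suppose that (\ref{eq:pointed}) is general, that $G$ is a separable quartic, and that $C(\Q)$ is infinite. Suppose also that $F_5$ is not constant on $C$, and that $F_5(Q)=0$ and $F_6(Q)\neq0$ for some $Q\in C(\overline\Q)$. Then $S(\Q)$ is Zariski dense.
\end{lemma}

\begin{proof}
The curve $C$ is geometrically irreducible. Setting $t=-F_5/F_6$ in (\ref{eq:section}) defines a rational map $\varphi\colon C\dashrightarrow S$ over $\Q$. It is regular at $Q$, and $\varphi(Q)=P$. The function $t$ on $C$ vanishes at $Q$ but not identically, so it is not constant.

The points of order at most 12 form a closed subset of the union of the smooth fibers, and this subset does not contain $P$. Hence all but finitely many points of $C$ map to points on smooth fibers that are not of order at most 12. By Mazur's theorem, all but finitely many points of $C(\Q)$ map to points of infinite order. These lie on infinitely many fibers.
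\end{proof}

The following proposition is essentially due to Bhargava \cite{Bh}. We include a short deduction from \cite{BSh,BSk}.

\begin{proposition}\label{prop:quartics}
For all large $Y$, there are $\gg Y^5$ separable quartics $G\in\Z[p]$ with $\|G\|\leq Y$ such that $v^2=G(p)$ has infinitely many rational solutions.
\end{proposition}

\begin{proof}
By the main theorem of \cite{BSk}, there are $\gg Y^5$ pairwise non-isomorphic elliptic curves $E\colon y^2=x^3+Ax+B$ of rank 1, with integers $|A|\leq Y^2$ and $|B|\leq Y^3$. For each of them choose a non-zero class in $E(\Q)/2E(\Q)$. By \cite[Theorem 3.5]{BSh}, this class is represented by an integral binary quartic $G$ with no rational linear factor and with invariants $I\ll Y^2$ and $J\ll Y^3$. The genus one curve $v^2=G$ is isomorphic to $E$. So different curves $E$ give different $\mathrm{GL}_2(\Z)$-classes of quartics.

By reduction theory \cite[Section 2.1]{BSh}, each of these classes contains a quartic $G=\sum_{i=0}^4G_ip^{4-i}$ with
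\begin{equation}\label{eq:box}
|G_i|\ll Ys^{2i-4}\qquad(0\leq i\leq4)
\end{equation}
for some $s\in\{1,2,4,8,\ldots\}$. Since $G_0\neq0$, all five bounds in (\ref{eq:box}) are $\gg1$. A box of this shape therefore contains $O(Y^5)$ integral points. The $s^2$ quartics $G(p+j)$ with $0\leq j<s^2$ are distinct, lie in the class of $G$, and satisfy (\ref{eq:box}) with a larger absolute constant. So only $O(Y^5/s^2)$ classes occur for a given $s$.

Summing over $s$, we find an absolute constant $s_0$ such that $\gg Y^5$ of our classes occur with $s\leq s_0$. Each of these contains a quartic with $\|G\|\ll Y$. Replacing $Y$ by a constant multiple finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:pointed}}]
The number of equations of height at most $H$ is $\asymp H^{6+12+9+4}=H^{31}$. Choose even integers $a_0,\ldots,a_5$ with $|a_i|\leq\eta H$, and an integer $b_5$ with $|b_5|\leq\eta H^2$. If the absolute constant $\eta>0$ is small enough, then the first bracket in (\ref{eq:G}) has integer coefficients of size at most $H^2/2$. Every integral quartic $G$ with $\|G\|\leq H^2/2$ then arises from exactly one choice of integers $b_0,\ldots,b_4$, and these satisfy $|b_i|\leq H^2$. By Proposition \ref{prop:quartics}, there are $\gg H^{6+2+10}=H^{18}$ choices of the $a_i$ and $b_i$ for which $G$ is a separable quartic and $C(\Q)$ is infinite.

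Fix such a choice, and any $c_0$. We use (\ref{eq:F56}). Since $p$ is not constant on $C$, at most one value of $c_1$ makes $F_5$ constant on $C$. For any other $c_1$, the function $F_5-c_2$ omits at most two values on $C(\overline\Q)$, because $C$ has two points at infinity. So $F_5$ has a zero $Q$ for all but at most two values of $c_2$. Then $F_6(Q)\neq0$ for all but at most one value of $d$.

This gives $\gg H^{18+9+4}=H^{31}$ equations of height at most $H$. By Lemma \ref{lem:normal}, only $o(H^{31})$ of them are not general. Lemma \ref{lem:criterion} applies to the others.
\end{proof}

\section{The case of a random sextic: proof of Theorem \ref{thm:many}}\label{sec:many}

We use a second moment over the coefficients, as Br\"udern and Dietmann \cite{BD} and Browning, Le Boudec and Sawin \cite{BLS} do for hypersurfaces of higher dimension. We count only points that are close to the base point at the real place and at all small primes. This makes the local densities at those places independent of $g$.

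\begin{notation}
Fix $p_0\geq3$, and let $u$ be the product of the primes up to $p_0$. We let $H\to\infty$. Implied constants and terms $o(1)$ may depend on $u$ unless they are called absolute, and they are uniform in everything else. Put
$$L=\log H,\qquad T=\lfloor H^3/L\rfloor,\qquad X=HTL,\qquad M=T^6,\qquad \kappa=\frac{1-2^{-1/2}}{u^6X}.$$
Let $\mathcal T$ be the set of coprime pairs $\tau=(z,w)$ with $T<z,w\leq2T$. These pairs give distinct points of $\P^1(\Q)$, and $\#\mathcal T\gg T^2$ with an absolute constant. Let $\mathcal G$ be the set of integral sextic forms with $\|g\|\leq H^6$, and write $\Av$ for the average over $g\in\mathcal G$.
\end{notation}

For $\tau\in\mathcal T$ put $A_\tau=u^4f(\tau)$, so that $A_\tau\ll X^4/L^4$. Define
$$x=1+u^6\xi,\qquad y=1+A_\tau/2+u^6\eta,\qquad \Phi_\tau(\xi,\eta)=(y^2-x^3-A_\tau x)/u^6.$$
Expanding gives
\begin{equation}\label{eq:Phi}
\Phi_\tau=(uf(\tau)/2)^2+(2+A_\tau)\eta-(3+A_\tau)\xi+u^6(\eta^2-3\xi^2-u^6\xi^3)\in\Z[\xi,\eta].
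\end{equation}
Let $r_\tau(n)$ be the number of $(\xi,\eta)\in\Z^2$ with $\Phi_\tau(\xi,\eta)=n$, $X^2<x\leq2X^2$ and $y>0$. Put $Z_\tau=r_\tau(g(\tau))$, viewed as a function of $g$. If $Z_\tau>0$, then $(x/u^2,y/u^3)$ is a non-integral point on the Weierstrass curve with coefficients $f(\tau),g(\tau)$. By Nagell--Lutz, the fiber over $\tau$ then has positive rank, provided that it is smooth.

For an integer $\delta\geq1$ we put
$$\rho_\tau(n,\delta)=\delta^{-1}\#\{(\xi,\eta)\bmod\delta:\Phi_\tau(\xi,\eta)\equiv n\bmod\delta\}.$$

\begin{lemma}\label{lem:progression}
For $\tau\in\mathcal T$, $1\leq\delta\leq4T^2$ and $|n|\leq10^3H^6T^6$, we have
$$\frac1M\sum_{m=1}^Mr_\tau(n+\delta m)=(1+o(1))\,\kappa\,\rho_\tau(n,\delta).$$
\end{lemma}

\begin{proof}
The sum counts pairs $(\xi,\eta)$ with $n<\Phi_\tau\leq n+\delta M$ that lie in one of $\delta\rho_\tau(n,\delta)$ classes modulo $\delta$. Fix one class. This fixes $x$ and $y$ modulo $u^6\delta$.

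For each $x\in(X^2,2X^2]$, the number $y^2$ ranges over an interval of length $u^6\delta M$. Both endpoints are $(1+o(1))x^3$, because $A_\tau x$, $n$ and $\delta M$ are all $o(X^6)$. So $y$ ranges over an interval of length $(1+o(1))u^6\delta M/(2x^{3/2})$. As $M/X^3\to\infty$, this interval contains $(1+o(1))M/(2x^{3/2})$ admissible values of $y$. As $X^2/\delta\to\infty$, summing over the admissible $x$ gives
$$(1+o(1))\frac M{u^6\delta}\int_{X^2}^{2X^2}\frac{dx}{2x^{3/2}}=(1+o(1))\frac{M\kappa}{\delta}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:interpolate}
Let $\tau\in\mathcal T$, $e\in\{5,6\}$ and $m\in\Z$. There is an integral binary form $h$ of degree $e$ with $h(\tau)=m$ and $\|h\|\ll T+|m|/T^e$.
\end{lemma}

\begin{proof}
Write $\tau=(z,w)$. Since $z$ is a unit modulo $w$, we can choose integers $h_0,\ldots,h_{e-1}\in[0,w)$ in turn so that $m-\sum_{i<e}h_iz^{e-i}w^i$ is divisible by $w^e$. Let $h_e$ be the quotient, and take the form with coefficients $h_0,\ldots,h_e$.
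\end{proof}

\begin{proposition}\label{prop:moments}
There is an absolute constant $c>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For $\tau\in\mathcal T$, we have $\Av[Z_\tau]\geq(1+o(1))\kappa$ and $\Av[Z_\tau(Z_\tau-1)]=o(\kappa)$.
\item[(ii)] For distinct $\tau_1=(z_1,w_1)$ and $\tau_2=(z_2,w_2)$ in $\mathcal T$, with $\delta=|z_1w_2-z_2w_1|$, we have
$$\Av[Z_{\tau_1}Z_{\tau_2}]\leq(1+o(1))\,\kappa^2\prod_{p\mid\delta,\ p\nmid u}(1+cp^{-1/2}).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal G^\pm$ be the set of integral sextic forms with $\|g\|\leq(1\pm1/L)H^6$. Then $\#\mathcal G^\pm\sim\#\mathcal G$, and $|g(\tau)|\leq10^3H^6T^6$ on $\mathcal G^+$. Since $T^2\leq H^6/L^2$, an integral sextic form $h$ with $\|h\|\ll T^2$ satisfies, for large $H$,
\begin{equation}\label{eq:shift}
\mathcal G^-+h\ \subset\ \mathcal G\ \subset\ \mathcal G^++h.
\end{equation}

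(i) For $1\leq m\leq M$, Lemma \ref{lem:interpolate} and (\ref{eq:shift}) give
$$\sum_{g\in\mathcal G}r_\tau(g(\tau))\geq\sum_{g\in\mathcal G^-}r_\tau(g(\tau)+m).$$
Averaging over $m$ and applying Lemma \ref{lem:progression} with $\delta=1$ gives the first claim.

For the second claim, fix $n$. Translate the set $\{g\in\mathcal G:g(\tau)=n\}$ by the sextics of Lemma \ref{lem:interpolate} for $1\leq m\leq H^6T^6$. The translates are disjoint and lie in a box of side $O(H^6)$. So $g(\tau)=n$ with probability $O(H^{-6}T^{-6})=O(L^6/X^6)$. Next, $\sum_nr_\tau(n)(r_\tau(n)-1)$ counts pairs of distinct points $(x_1,y_1),(x_2,y_2)$ with
$$y_1^2-y_2^2=(x_1^3+A_\tau x_1)-(x_2^3+A_\tau x_2).$$
Here $x_1\neq x_2$, because $y_1,y_2>0$. The function $x^3+A_\tau x$ is strictly increasing on $(X^2,2X^2]$, so the right side is a non-zero integer of size $O(X^6)$. By the divisor bound, there are $O(X^{9/2})$ such pairs. Hence $\Av[Z_\tau(Z_\tau-1)]\ll L^6X^{-3/2}=o(\kappa)$.

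(ii) We have $1\leq\delta\leq4T^2$. Let $\ell_i=w_iz-z_iw$, so that $\ell_i(\tau_i)=0$ and $|\ell_1(\tau_2)|=|\ell_2(\tau_1)|=\delta$. Given $1\leq m_1,m_2\leq M$, Lemma \ref{lem:interpolate} gives quintic forms $h_i$ with $h_i(\tau_i)=m_i$ and $\|h_i\|\ll T$. For suitable signs, the sextic $h=\pm\ell_2h_1\pm\ell_1h_2$ satisfies $h(\tau_i)=\delta m_i$ and $\|h\|\ll T^2$. By (\ref{eq:shift}),
$$\sum_{g\in\mathcal G}Z_{\tau_1}Z_{\tau_2}\leq\sum_{g\in\mathcal G^+}r_{\tau_1}(g(\tau_1)+\delta m_1)\,r_{\tau_2}(g(\tau_2)+\delta m_2).$$
Average over $m_1,m_2$ and apply Lemma \ref{lem:progression} to both factors. Since $\delta=o(H^6)$, each class of sextics modulo $\delta$ contains $(1+o(1))\delta^{-7}\#\mathcal G$ elements of $\mathcal G^+$. As $g$ runs over these classes, $g(\tau_1)$ is uniformly distributed modulo $\delta$. Moreover, $\tau_2\equiv\lambda\tau_1\bmod\delta$ for a unit $\lambda$, so $g(\tau_2)\equiv\lambda^6g(\tau_1)\bmod\delta$. We obtain
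$$\Av[Z_{\tau_1}Z_{\tau_2}]\leq(1+o(1))\kappa^2\sigma,\qquad \sigma=\frac1\delta\sum_{n\bmod\delta}\rho_{\tau_1}(n,\delta)\rho_{\tau_2}(\lambda^6n,\delta).$$

By the Chinese remainder theorem, $\sigma$ is the product of the corresponding expressions $\sigma_p$ for the prime powers $p^e$ exactly dividing $\delta$. If $p\mid u$, then (\ref{eq:Phi}) shows that $\Phi_\tau$ is congruent modulo $p$ to a constant plus $2\eta-3\xi$. Hensel's lemma then gives $\rho_\tau(n,p^e)=1$ for all $n$, so $\sigma_p=1$.

If $p\nmid u$, we use orthogonality of characters to write
$$\sigma_p=\sum_{b\bmod p^e}\psi_1(-\lambda^6b)\psi_2(b),\qquad \psi_j(b)=p^{-2e}\sum_{\xi,\eta\bmod p^e}\exp\big(2\pi i\,b\,\Phi_{\tau_j}(\xi,\eta)/p^e\big).$$
The term $b=0$ equals 1. Let $b$ have additive order $p^l>1$. Changing variables to $(x,y)$ writes $\psi_j(b)$ as a product of two normalized exponential sums modulo $p^l$. The sum over $y$ is a Gauss sum, of absolute value $p^{-l/2}$. The sum over $x$ involves a cubic with unit leading coefficient, so it is $O(p^{-l/4})$ with an absolute constant, by Hua's bound \cite[Theorem 7.1]{Vau}. Therefore
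$$\sigma_p\leq1+O\Big(\sum_{l\geq1}p^l\cdot p^{-3l/2}\Big)\leq1+cp^{-1/2}.\qedhere$$
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:many}}]
Let $N=N(g)$ be the number of $\tau\in\mathcal T$ with $Z_\tau>0$, and put $\mu=\kappa\,\#\mathcal T$. Then $\mu\gg H^2/L^2$. The indicator function of $Z_\tau>0$ is at least $Z_\tau-Z_\tau(Z_\tau-1)$. So Proposition \ref{prop:moments}(i) gives $\Av[N]\geq(1+o(1))\mu$.

For fixed $\tau_1\in\mathcal T$, the value of $z_1w_2-z_2w_1$ determines $\tau_2\in\mathcal T$, since two solutions differ by an integer multiple of $\tau_1$. So for each $m\geq1$, at most $8T^2/m$ elements $\tau_2\neq\tau_1$ satisfy $m\mid\delta$. Expand the product in Proposition \ref{prop:moments}(ii) as a sum over the squarefree $m\mid\delta$ that are coprime to $u$, and use this bound for $m>1$. We get
$$\Av[N(N-1)]\leq\sum_{\tau_1\neq\tau_2}\Av[Z_{\tau_1}Z_{\tau_2}]\leq(1+\theta+o(1))\mu^2,\qquad \theta=c'\Big(\prod_{p>p_0}(1+cp^{-3/2})-1\Big),$$
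where $c'$ is absolute. It follows that
$$\Av[(N-\mu)^2]=\Av[N(N-1)]-(2\mu-1)\Av[N]+\mu^2\leq(\theta+o(1))\mu^2.$$
By Chebyshev's inequality, $N\geq\mu/2$ outside a proportion $4\theta+o(1)$ of $\mathcal G$.

For all but at most two forms $g$, the form $4f^3+27g^2$ is non-zero, and then at most 12 fibers are singular. For large $H$ we have $\mu/2-12\geq H^2/L^3$. So the proportion of $g$ for which the conclusion of the theorem fails is at most $4\theta+o(1)$, uniformly in $f$. Since $\theta\to0$ as $p_0\to\infty$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}\raggedright
\bibitem{Bh} M. Bhargava, \textit{A positive proportion of plane cubics fail the Hasse principle}, arXiv:1402.1131.
\bibitem{BSh} M. Bhargava and A. Shankar, \textit{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. 181 (2015).
\bibitem{BSk} M. Bhargava and C. Skinner, \textit{A positive proportion of elliptic curves over $\Q$ have rank one}, J. Ramanujan Math. Soc. 29 (2014).
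\bibitem{BLS} T. Browning, P. Le Boudec and W. Sawin, \textit{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023).
\bibitem{BD} J. Br\"udern and R. Dietmann, \textit{Random Diophantine equations, I}, Adv. Math. 256 (2014).
\bibitem{CLOP} I. Cheltsov, K. Loginov, D. Orlov and Yu. Prokhorov, \textit{Unirational del Pezzo surfaces of degree one}, arXiv:2608.15435.
\bibitem{Des} J. Desjardins, \textit{On the variation of the root number in families of elliptic curves}, J. London Math. Soc. 99 (2019).
\bibitem{DJ} J. Desjardins and V. Jovanovic, \textit{Construction and applications of trisections of low genus on del Pezzo surfaces of degree one}, arXiv:2504.08050.
\bibitem{DWdens} J. Desjardins and R. Winter, \textit{Density of rational points on a family of del Pezzo surfaces of degree one}, Adv. Math. 405 (2022).
\bibitem{DWtors} J. Desjardins and R. Winter, \textit{Torsion points and concurrent exceptional curves on del Pezzo surfaces of degree one}, arXiv:2210.11659.
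\bibitem{Diao} Y. Diao, \textit{Average root numbers in two isotrivial families of elliptic curves}, arXiv:2608.10702.
\bibitem{DDparity} T. Dokchitser and V. Dokchitser, \textit{Root numbers and parity of ranks of elliptic curves}, J. reine angew. Math. 658 (2011).
\bibitem{DDmod} T. Dokchitser and V. Dokchitser, \textit{A note on the Mordell--Weil rank modulo $n$}, J. Number Theory 131 (2011).
\bibitem{Hel} H. A. Helfgott, \textit{On the behaviour of root numbers in families of elliptic curves}, arXiv:math/0408141.
\bibitem{Kat} I. K\'atai, \textit{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).
\bibitem{KM} J. Koll\'ar and M. Mella, \textit{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. 139 (2017).
\bibitem{vLdV} R. van Luijk and V. de Vries, \textit{Eight lines on a del Pezzo surface of degree 1 that are concurrent in a non-torsion point}, arXiv:2612.30386.
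\bibitem{Maz} B. Mazur, \textit{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Pey} E. Peyre, \textit{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem{Roh} D. Rohrlich, \textit{Galois theory, elliptic curves, and root numbers}, Compositio Math. 100 (1996).
\bibitem{SvL} C. Salgado and R. van Luijk, \textit{Density of rational points on del Pezzo surfaces of degree one}, Adv. Math. 261 (2014).
\bibitem{Ter} J. Ter\"av\"ainen, \textit{On the Liouville function at polynomial arguments}, Amer. J. Math. 146 (2024).
\bibitem{Ulas} M. Ulas, \textit{Rational points on certain del Pezzo surfaces of degree one}, Glasgow Math. J. 50 (2008).
\bibitem{VA} A. V\'arilly-Alvarado, \textit{Density of rational points on isotrivial rational elliptic surfaces}, Algebra Number Theory 5 (2011).
\bibitem{Vau} R. C. Vaughan, \textit{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.
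\end{thebibliography}

\end{document}
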